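\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\ARC}{\dim_{\mathrm{ARC}}}
\newcommand{\ds}{d_{\mathrm s}}
\newcommand{\Gam}[1]{\Gamma_p\langle #1\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\title{Spectral dimension and conformal dimension\\ of metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

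\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a compact, doubling, linearly connected metric space with Ahlfors-regular conformal dimension $Q$. We prove that, for every $p>Q$, the number $Q$ is the infimum of the spectral dimensions of the local $p$-energies in the conformal gauge of $X$. No symmetry or self-similarity is assumed. As an application, $X$ carries a strongly local resistance form quasisymmetric to its metric if and only if $Q<2$. In that case $Q$ is the infimum of the spectral dimensions of sub-Gaussian diffusions on $X$. If $X$ also branches uniformly, each $q\in(Q,2)$ is realized by a heat kernel with $p_t(x,x)\asymp t^{-q/2}$.
\end{abstract}

\section{Introduction}

The Ahlfors-regular conformal dimension $\ARC(X,d)$ is the infimum of the dimensions of the Ahlfors-regular metrics quasisymmetric to $d$. It is a basic invariant of boundaries of hyperbolic groups and of Julia sets, and diffusions give information about it. Suppose that an Ahlfors $\alpha$-regular space carries a diffusion with sub-Gaussian heat kernel estimates of walk dimension $\beta$, so that the \emph{spectral dimension} is $\ds=2\alpha/\beta$. For length spaces, Chen \cite{Che26} proved that $\ARC=\alpha$ exactly when $\beta=2$. When $\ds<2$ there is also the quantitative bound
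\begin{equation}\label{e.kig}
\ARC(X,d)\le \ds,
\end{equation}
due to Kigami \cite{Kig20} for graph approximations and to Sasaya \cite{Sas24} for resistance forms. For a given diffusion it may be far from sharp. The Sierpi\'nski gasket has conformal dimension $1$ \cite{TW06}, while its Brownian motion has $\ds=\log9/\log5$.

In this work we let the diffusion vary, and show that \eqref{e.kig} then becomes a formula for the conformal dimension. To reach spaces of conformal dimension at least $2$, we allow $p$-energies. Throughout, $(X,d)$ is a compact metric space with $\#X\ge2$. The terminology is recalled in Section~\ref{s.pre}.

\begin{definition}
Let $p\in(1,\infty)$. A \emph{$p$-structure} on $(X,d)$ is a regular local $p$-Dirichlet space $(X,\theta,m,\sE_p,\sF_p,\Gamma_p)$ such that $\theta$ is quasisymmetric to $d$, and $\mathrm{VD}$, $\mathrm{PI}_p(\beta)$ and $\mathrm{Cap}_p(\beta)_\le$ hold for some $\beta>0$. Its \emph{spectral dimension} $\ds$ is the infimum of $pD/\beta$ over all $D$ for which
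\begin{equation}\label{e.vol}
m(B_\theta(x,r'))\le C(r'/r)^D\,m(B_\theta(x,r)),\qquad x\in X,\ 0<r\le r'.
\end{equation}
It is \emph{Ahlfors regular} if $(X,\theta,m)$ is Ahlfors $\alpha$-regular for some $\alpha$. In that case $\ds=p\alpha/\beta$.
\end{definition}

The standard constructions of such structures on fractals use symmetry \cite{BB89,Lin90,KZ92,MS25,Mur26} or assume conductive homogeneity \cite{Kig23}. Prescribed exponents have been realized on spaces built for the purpose \cite{Mur25} and on the interval \cite{AA26}. Kajino and Murugan \cite{KM23} optimize the walk dimension over metrics and measures, but keep the energy fixed. In our main result the space is given and the energy has to be found.

\begin{theorem}\label{t.main}
Let $(X,d)$ be doubling and linearly connected. Let $Q=\ARC(X,d)$ and $p\in(1,\infty)$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every $p$-structure with $\ds<p$ satisfies $Q\le\ds$. If $Q<p$, then every Ahlfors-regular $p$-structure has $\ds<p$.
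\item If $Q<q<p$, then there is a $p$-structure with $\ds\le q$. If in addition $X$ is uniformly branching, there is an Ahlfors-regular $p$-structure with $\ds=q$.
\end{enumerate}
In particular, for every $p>Q$,
\[
\ARC(X,d)=\inf\{\ds:\ \text{$p$-structures on }(X,d)\}.
\]
\end{theorem}

Part (1) is Kigami's argument in the present setting. The new content is part (2). To prove it, we take an Ahlfors $\alpha$-regular metric with $\alpha<q$ and put conductances on graphs at the scales $a^{-n}$, for a large $a$. From one scale to the next, all conductances grow by at least a factor of order $a^\tau$, where $\alpha+\tau<p$. This background carries almost no current. Over it we lay well-conducting nodes joined by isolated weak links, with one parameter for each link. Brouwer's theorem selects all parameters at once, so that each link in use has a prescribed effective conductance when all finer scales are included. This stops errors from accumulating. The background is only weakly attached to the nodes, so its cutoff Sobolev constant is a large power of $a$. We overcome this with a finite family of inequalities, in which that constant improves at each change of scale.

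Several tools have earlier sources. Fixed points of renormalization maps were used by Lindstr\o m \cite{Lin90}. The cutoff Sobolev inequality is due to Barlow and Bass \cite{BB04}, and we use the two-weight form of \cite{Ant25,EB26}. The redistribution of mass follows Vol'berg and Konyagin \cite{VK87}, the use of colours and decreasing separation scales follows \cite{Mac08}, and the limit of discrete energies follows \cite{KZ92,Kig23}.

Theorem~\ref{t.main} directly determines the possible exponents, up to one endpoint.

\begin{corollary}
Let $(X,d)$ be doubling, linearly connected and uniformly branching, with $Q=\ARC(X,d)<p$. The set of values of $p\alpha/\beta$ over all Ahlfors-regular $p$-structures is $(Q,p)$ or $[Q,p)$.
\end{corollary}

For $p=2$ the energies we construct are Dirichlet forms. This gives a converse to the theorems of Kigami and Sasaya.

\begin{theorem}\label{t.dif}
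Let $(X,d)$ be doubling and linearly connected, and let $Q=\ARC(X,d)$. The following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $Q<2$.
\item $X$ carries a strongly local resistance form whose resistance metric is quasisymmetric to $d$.
\item There are a metric $\theta$ quasisymmetric to $d$, a doubling measure $m$, and a strongly local regular Dirichlet form on $L^2(X,m)$ that satisfies $\mathrm{HKE}(\beta)$ with respect to $\theta$ for some $\beta$, with $\ds<2$.
\end{enumerate}
If they hold, then every doubling measure can serve as $m$ in \textup{(c)}, and the infimum of $\ds$ in \textup{(c)} equals $Q$. If $X$ is also uniformly branching and $q\in(Q,2)$, one can arrange that $(X,\theta,m)$ is Ahlfors regular and $p_t(x,x)\asymp t^{-q/2}$ for all $x\in X$ and $t\in(0,1]$.
\end{theorem}

\begin{remark}
We comment on the hypotheses and on what is left open.
\begin{enumerate}[label=\textup{(\roman*)}]
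\item Doubling and linear connectivity are necessary for (c); the latter follows from the chain estimate of \cite{Mur20}. Some branching is needed for the last assertion. On an interval the resistance is additive, so the Ahlfors-regular case forces $\ds=1$.
\item The value $\ds=Q$ occurs in the Gaussian case of \cite{Che26}. We do not decide in general when the infimum is attained, and we do not treat the range $\ds\ge p$. Our energies need not respect any self-similarity of $X$.
\end{enumerate}
\end{remark}

Section~\ref{s.pof} contains the proof of Theorem~\ref{t.main}, and Section~\ref{s.app} that of Theorem~\ref{t.dif}. Two geometric lemmas are proved in Appendix~\ref{s.apdx}.

\begin{notation}
Balls are open. We write $\osc_Ef=\sup_Ef-\inf_Ef$, and $f_B$ for the $m$-average of $f$ over $B$. The relation $f\asymp g$ means $C^{-1}g\le f\le Cg$, where $C$ may change from line to line.
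\end{notation}

\subsection{Preliminaries}\label{s.pre}

A metric $\theta$ is \emph{quasisymmetric} to $d$ if $\theta(x,y)/\theta(x,z)\le\eta(d(x,y)/d(x,z))$ for some homeomorphism $\eta$ of $[0,\infty)$ and all $x,y,z$ with $x\ne z$. A measure $m$ is \emph{Ahlfors $\alpha$-regular} if $m(B(x,r))\asymp r^\alpha$ for $r\le\diam X$. The space is \emph{doubling} if each ball is covered by boundedly many balls of half the radius. It is \emph{linearly connected} if any two points $x,y$ lie in a continuum of diameter at most $Cd(x,y)$.

\begin{definition}
$X$ is \emph{uniformly branching} if there is $\eta>0$ with the following property. Every ball $B(x,r)$ with $r\le\diam X$ contains three points, any two of which are joined by a continuum in $B(x,r)$ at distance at least $\eta r$ from the third.
\end{definition}

Sierpi\'nski gaskets and carpets, the Vicsek set and the Menger sponge are examples. Doubling, linear connectivity and uniform branching are quasisymmetric invariants.

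We follow \cite[Section~2]{EB26}. A \emph{regular local $p$-Dirichlet space} on $X$ consists of a Radon measure $m$ of full support, a subspace $\sF_p\subset L^p(X,m)$, and finite measures $\Gam f$, $f\in\sF_p$, of total mass $\sE_p(f)$, such that:
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item $(\|f\|_{L^p}^p+\sE_p(f))^{1/p}$ is a complete norm, and $\sF_p\cap C(X)$ is dense in both $\sF_p$ and $C(X)$;
\item for each Borel set $E$, the map $f\mapsto\Gam f(E)^{1/p}$ is a seminorm, and it vanishes at $f$ if $E$ is open and $f$ is a.e.\ constant on $E$;
\item $\varphi\circ f\in\sF_p$ and $\Gam{\varphi\circ f}\le\Gam f$ if $\varphi$ is $1$-Lipschitz and $\varphi(0)=0$;
\item if $f_j\to f$ in $L^p$ with bounded energies, then $f\in\sF_p$ and $\Gam f(E)\le\liminf_j\Gam{f_j}(E)$ for each Borel set $E$.
\end{enumerate}
The condition $\mathrm{VD}$ says that $m$ is doubling. The condition $\mathrm{PI}_p(\beta)$ says that
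\[
\int_{B(x,r)}|f-f_{B(x,r)}|^p\,dm\le Cr^\beta\,\Gam f(B(x,Cr))
\]
for all balls and all $f\in\sF_p$. The condition $\mathrm{Cap}_p(\beta)_\le$ says that, for some $\lambda>1$ and every ball, there is $\phi\in\sF_p$ with $\one_{B(x,r)}\le\phi\le\one_{B(x,\lambda r)}$ and $\sE_p(\phi)\le Cm(B(x,r))r^{-\beta}$. Under $\mathrm{VD}$, a covering argument shows that any $\lambda>1$ will do.

We use one direction of the description of $\ARC$ by combinatorial modulus, due to Keith and Kleiner and to Carrasco Piaggio.

\begin{theorem}[\cite{Car13}]\label{t.car}
Let $X$ be doubling and connected, and let $q>0$. Suppose that for each $\lambda\ge1$ the following holds. For every ball $B(x,r)$ with $r\le\diam X$ and every maximal $\epsilon r$-separated set $V$, there is $\varrho:V\to[0,\infty)$ whose sum is at least $1$ along each sequence of distinct points of $V$ that starts in $B(x,r)$, ends outside $B(x,2r)$, and has steps at most $\lambda\epsilon r$. Moreover $\sum_V\varrho^q\to0$ as $\epsilon\to0$, uniformly in $x,r,V$. Then $\ARC(X,d)\le q$.
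\end{theorem}

\section{Proof of Theorem \ref{t.main}}\label{s.pof}

\begin{proof}[Proof of Theorem \ref{t.main}-\textup{(1)}]
Balls are taken in the metric $\theta$ of the structure. Suppose $\ds<p$. Choose $D$ satisfying \eqref{e.vol}, and $q$ with $pD/\beta<q<p$. Let $x,r,V,\lambda$ be as in Theorem~\ref{t.car}. Take $\phi$ with $\one_{B(x,5r/4)}\le\phi\le\one_{B(x,7r/4)}$ and $\sE_p(\phi)\le Cm(B(x,r))r^{-\beta}$. Set
\[
\varrho(y)=\max\{|\phi_{B(y,\epsilon r)}-\phi_{B(y',\epsilon r)}|:\ y'\in V,\ \theta(y,y')\le\lambda\epsilon r\}.
\]
For small $\epsilon$, this function has the required sums and vanishes outside $B(x,2r)$. For $y\in V\cap B(x,2r)$ put
\[
\mu_y=\frac{m(B(y,\epsilon r))}{m(B(x,r))},\qquad \xi_y=\frac{r^\beta\,\Gam\phi(B(y,C\epsilon r))}{m(B(x,r))}.
\]
Then $\sum\mu_y+\sum\xi_y\le C$ and $\mu_y\ge C^{-1}\epsilon^D$, while $\mathrm{PI}_p(\beta)$ gives $\varrho(y)^p\le C\epsilon^\beta\xi_y/\mu_y$. By H\"older's inequality,
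\[
\sum\varrho(y)^q\le C\epsilon^{\beta q/p-D}\sum\xi_y^{q/p}\mu_y^{1-q/p}\le C\epsilon^{\beta q/p-D}\longrightarrow0.
\]
Thus $Q\le q$, and hence $Q\le\ds$.

Next let $d'$ be an Ahlfors $q$-regular metric quasisymmetric to $d$, with $q<p$. Suppose that the structure is Ahlfors $\alpha$-regular with $\alpha\ge\beta$. Let $\{y_j\}$ be a maximal $\epsilon$-separated set. Take $\one_{B(y_j,\epsilon)}\le\phi_j\le\one_{B(y_j,2\epsilon)}$ with $\sE_p(\phi_j)\le C\epsilon^{\alpha-\beta}\le C$. The functions
$\psi_j=\min(1,\sum_{i\le j}\phi_i)-\min(1,\sum_{i<j}\phi_i)$
form a partition of unity with $0\le\psi_j\le\phi_j$. Each depends on boundedly many $\phi_i$, so $\sE_p(\psi_j)\le C$. Fix $o\in X$, and let $f=d'(o,\cdot)$ and $f_\epsilon=\sum f(y_j)\psi_j$. By (D2),
\[
\sE_p(f_\epsilon)\le C\sum_j\big(\diam_{d'}B(y_j,3\epsilon)\big)^p.
\]
The same sum with exponent $q$ is bounded, by quasisymmetry and the regularity of $d'$. So $\sE_p(f_\epsilon)\to0$. Since $f_\epsilon\to f$ in $L^p$, the Poincar\'e inequality makes $f$ constant, which is absurd.
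\end{proof}

Part (2) follows from the next proposition, whose proof occupies the rest of the section.

\begin{proposition}\label{p.con}
Let $(X,d)$ be linearly connected and Ahlfors $\alpha$-regular, and let $0<\tau'<\tau<p-\alpha$. There are a function $c:X\times(0,\infty)\to(0,\infty)$ and a triple $(\sE_p,\sF_p,\Gamma_p)$, with $\sF_p\subset C(X)$, that defines a regular local $p$-Dirichlet space for every doubling measure. For $x\in X$ and $0<r\le r'\le2\diam X$ they satisfy:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $c(x,r)\ge C^{-1}(r'/r)^{\tau'}c(x,r')$, and $c(y,r')\asymp c(x,r)$ if $r'\le2r$ and $d(x,y)\le2r$;
\item $c(x,r)\,(\osc_{B(x,r)}f)^p\le C\,\Gam f(B(x,Cr))$ for all $f\in\sF_p$;
\item there is $\phi\in\sF_p$ with $\one_{B(x,r)}\le\phi\le\one_{B(x,2r)}$ and $\sE_p(\phi)\le Cc(x,r)$.
\end{enumerate}
If $X$ is uniformly branching, one can also arrange that
\begin{enumerate}[label=\textup{(\arabic*)},start=4]
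\item $m(B(x,r))\asymp c(x,r)^{-\alpha/\tau}$ for some doubling measure $m$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t.main}-\textup{(2)}]
After a quasisymmetric change, $d$ is Ahlfors $\alpha$-regular with $\alpha<q$. Apply Proposition~\ref{p.con}. Let $m$ be any doubling measure, satisfying \eqref{e.vol} for $d$ with exponent $D$, and put $\Psi(x,r)=m(B(x,r))/c(x,r)$. By (1), the ratio $\Psi(x,r')/\Psi(x,r)$ lies between constant multiples of two positive powers of $r'/r$, and $\Psi(x,d(x,y))$ is comparable to a quasimetric. By \cite[Proposition~14.5]{Hei01} there are $\beta>0$ and a metric $\theta$ with
\[
\theta(x,y)^\beta\asymp\Psi(x,d(x,y)).
\]
The power bounds show that $\theta$ is quasisymmetric to $d$ and that
\[
B(x,r/C)\subset B_\theta(x,\Psi(x,r)^{1/\beta})\subset B(x,Cr).
\]
Hence $m$ is doubling for $\theta$, and (2) and (3) become $\mathrm{PI}_p(\beta)$ and $\mathrm{Cap}_p(\beta)_\le$. By (1),
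\[
\frac{\Psi(x,r')}{\Psi(x,r)}\ge C^{-1}\Big(\frac{m(B(x,r'))}{m(B(x,r))}\Big)^{1+\tau'/D}.
\]
So we have a $p$-structure with
\begin{equation}\label{e.ds}
\ds\le\frac{pD}{D+\tau'}.
\end{equation}
Since $\alpha<q<p$, there is $\tau_0\in(0,p-\alpha)$ with $p\alpha/(\alpha+\tau_0)=q$. For the first assertion take $\tau'=\tau_0$, and let $m$ be the Ahlfors-regular measure, so that $D=\alpha$. For the second take $\tau=\tau_0$ and the measure in (4). Then $m(B(x,r))\asymp\Psi(x,r)^{\alpha/(\alpha+\tau)}$, so $(X,\theta,m)$ is Ahlfors regular and $\ds=q$.
\end{proof}

\subsection{Networks and conductances}

Normalize $\diam X=1/2$. A constant is \emph{structural} if it depends only on $X$, $p$ and $\tau$. Until Section~\ref{s.lim}, $C$ and the constants in $\asymp$ are structural, while $C_A$ may also depend on a number $A$ fixed below. The scale ratio $a$ is chosen last and is assumed large throughout. Put $\ell=\log a$ and $r_n=a^{-n}$.

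Choose maximal $r_n$-separated sets $V_0=\{o\}\subset V_1\subset\cdots$. Let $G_n$ be the graph on $V_n$ in which $x\sim y$ if $0<d(x,y)\le3r_n$. Its path metric $\rho_n$ satisfies $d\le3r_n\rho_n$. Ahlfors regularity and linear connectivity give:
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item $\#(V_n\cap B(x,\lambda r_n))\le C\lambda^\alpha$ for $\lambda\ge1$, and $\#(V_{n+1}\cap B(x,r_n))\asymp a^\alpha$;
\item distinct $x,y\in V_n$ are joined by a simple path of $G_n$ in $B(x,Cd(x,y))$, which has at most $C(d(x,y)/r_n)^\alpha$ vertices.
\end{enumerate}
Let $\gamma=\alpha$ in general. If $X$ is uniformly branching, let $\gamma\in[1,\alpha)$ be given by Lemma~\ref{l.por}. In either case, neighbours $u,v$ in $G_n$ are joined by a path of $G_{n+1}$ in $B(u,Cr_n)$ with at most $Ca^\gamma$ vertices.

When the level $n$ is understood, we write $\rho=\rho_{n+1}$.

\begin{definition}
An \emph{$h$-network} of level $n$ consists of \emph{nodes} and \emph{links} in $G_{n+1}$. The nodes are connected sets $K_v\ni v$, one for each $v\in V_n$. The links are paths $\sigma_e$ of length exactly $h$, each joining two distinct nodes. Any two of these sets are at $\rho$-distance at least $h$, except for a link and a node that it joins. The \emph{star} of $v$ is the union of $K_v$ and the links at $K_v$. The union of all nodes and links is denoted by $\Sigma$.
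\end{definition}

A link is therefore a shortest path between its two nodes. The next lemma is proved in Appendix~\ref{s.apdx}.

\begin{lemma}\label{l.net}
There is a structural $M\ge6$ such that, for all integers $n\ge0$ and $1\le h\le a/M$, some $h$-network of level $n$ has the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The star of $v$ lies in $B(v,Mr_n)$, and $\#K_v\le Ma^\gamma$.
\item Two nodes are joined by at most one link. The nodes of two neighbours in $G_n$ are joined by a chain of at most $M$ links.
\end{enumerate}
\end{lemma}

Fix the structural numbers
\[
\varepsilon=\frac{p-\alpha-\tau}2,\quad k=\lceil p^2\rceil,\quad\delta=\frac{\min(1,\varepsilon)}{4k},\quad b=p(p+1),\quad\Lambda=\Big\lceil\frac{7b}\delta\Big\rceil,\quad\nu=\frac\alpha\tau,
\]
and put
\[
s=\Big\lfloor\frac a{2\Lambda M}\Big\rfloor,\qquad g=\Lambda s,\qquad\kappa=\frac{b\ell}g.
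\]
Then $s\asymp g\asymp a$, $g\ge10s$, $\kappa s\asymp\ell$ and $7\kappa s\le\delta\ell$. At each level fix a $2g$-network from Lemma~\ref{l.net}. Let $z_e$ be the midpoint of $\sigma_e$. It is at $\rho$-distance at least $g$ from every node and every other link.

Give each link a parameter $t_e\in[0,b\ell]$. Using the network of level $n$, define on $V_{n+1}$
\[
H(x)=\min\Big\{b\ell,\ \min_e\big(t_e+\kappa\rho(x,z_e)\big)\Big\},\qquad U(x)=\big(H(x)-\rho(x,\Sigma)\big)^+.
\]
Thus $U=b\ell$ on the nodes, $U$ dips to $t_e$ in the middle of $\sigma_e$, and $U=0$ where $\rho(\cdot,\Sigma)\ge b\ell$. The function $H$ is $\kappa$-Lipschitz and $U$ is $2$-Lipschitz for $\rho$.

Let $\chi(v,x)=(2-d(v,x)/r_n)^+$. Define conductances $c_n:V_n\to(0,\infty)$ by $c_0(o)=1$ and
\begin{equation}\label{e.rec}
c_{n+1}(x)^{-\nu}=e^{-\nu U(x)}\sum_{v\in V_n}\frac{\chi(v,x)}{Z_v}\,c_n(v)^{-\nu}.
\end{equation}
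Here $Z_v=a^\alpha$ in general, and $Z_v=\sum_x\chi(v,x)e^{-\nu U(x)}$ in the uniformly branching case. In that case $U>0$ at no more than $Ca^\gamma\ell^\alpha$ vertices of $B(v,r_n)$, so $Z_v\asymp a^\alpha$ by (G1).

\begin{lemma}\label{l.har}
For all parameters, $c_n(x)\le e^3c_n(y)$ whenever $x\sim y$. Moreover,
\begin{equation}\label{e.c}
c_{n+1}(x)\asymp a^\tau e^{U(x)}c_n(v)\qquad\text{if }x\in V_{n+1},\ v\in V_n,\ d(x,v)\le Cr_n.
\end{equation}
\end{lemma}

\begin{proof}
Assume the first claim at level $n$. By (G2), the values of $c_n$ within distance $Cr_n$ of $v$ are comparable. So the sum in \eqref{e.rec} is comparable to $a^{-\alpha}c_n(v)^{-\nu}$, which gives \eqref{e.c}. When $x$ is replaced by a neighbour, each $\chi(v,x)$ changes by at most $3/a$. The sum then changes by a factor at most $1+C/a\le e^\nu$. As $U$ is $2$-Lipschitz, the first claim holds at level $n+1$.
\end{proof}

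In particular, $c_{n+1}(x)\ge a^{\tau'}c_n(v)\ge2c_n(v)$ in \eqref{e.c}. Now let $e$ be a link at $K_v$. If $\rho(x,z_e)\le7s$ and $U(x)>0$, then $U(x)\le t_e+\delta\ell-\rho(x,\sigma_e)$. Summing with (G1) gives
\begin{equation}\label{e.zone}
\sum_{\rho(x,z_e)\le7s,\ U(x)>0}c_{n+1}(x)\le Ca^{1+\tau+\delta}e^{t_e}c_n(v).
\end{equation}

\subsection{Choice of the parameters}

Fix $N\ge1$. Let $Y$ be the metric graph obtained from $G_N$ by making each edge a unit interval. For $y\in Y$ let $[y]\in V_N$ be a nearest vertex. We say that $y\in B(x,r)$ if $[y]\in B(x,r)$. Functions on $Y$ are Lipschitz, $f'$ is the derivative along edges, and integrals are taken against $c_N([y])\,dy$.

Let $R=2M+7$, and put
\[
E_{n,x}(f)=\int_{B(x,Tr_n)}|f'|^p,\qquad x\in V_n.
\]
Here $T$ is a structural constant, so large that the paths, chains of links and balls $B_e$ used below near $x$ lie in $B(x,(T-1)r_n)$. We assume $a\ge2T$. Consider the following statements, for all functions $f$ on $Y$.

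\begin{enumerate}
\item[$(\mathrm P_n)$] $c_n(x)|f(x)-f(y)|^p\le A\,E_{n,x}(f)$ whenever $x\sim y$ in $G_n$.
\item[$(\mathrm C_n)$] For each $x\in V_n$ there is $\phi_x$ with $\one_{B(x,r_n)}\le\phi_x\le\one_{B(x,Rr_n)}$ and $\int|\phi_x'|^p\le Ac_n(x)$ such that, for $j=0,\dots,k$,
\begin{equation}\label{e.cs}
\int|f-f(x)|^p|\phi_x'|^p\le(A+a^{k-j})E_{n,x}(f)+a^{2j\delta-\varepsilon}c_n(x)(\osc_Yf)^p.
\end{equation}
\end{enumerate}

\begin{proposition}\label{p.ind}
There is a structural $A$ such that, for every sufficiently large $a$ and every $N$, some choice of parameters satisfies $(\mathrm P_n)$ and $(\mathrm C_n)$ for all $0\le n\le N$.
\end{proposition}

We first record some consequences of these statements. If $(\mathrm P_i)$ holds and $y_0,\dots,y_J$ is a simple path in $G_i$, then H\"older's inequality and bounded overlap give
\begin{equation}\label{e.path}
|f(y_0)-f(y_J)|^p\le C_A\Big(\sum_lc_i(y_l)^{-1/(p-1)}\Big)^{p-1}\int_{\bigcup_lB(y_l,Tr_i)}|f'|^p.
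\end{equation}
If $(\mathrm C_i)$ holds, then $\sum_{x\in V_i}\phi_x\ge1$. For $\psi:V_i\to\mathbb R$ set
\[
I\psi=\frac{\sum_x\psi(x)\phi_x}{\sum_x\phi_x},\qquad|\nabla\psi|(x)=\max_{z\in V_i\cap B(x,2Rr_i)}|\psi(x)-\psi(z)|.
\]
Then
\begin{equation}\label{e.int}
|I\psi-\psi(x)|\le|\nabla\psi|(x)\ \text{ on }B(x,Rr_i),\qquad|(I\psi)'|\le\sum_x|\nabla\psi|(x)\,|\phi_x'|.
\end{equation}
The last sum has boundedly many nonzero terms at almost every point.

\begin{lemma}\label{l.osc}
Let $n<N$, and assume $(\mathrm P_i)$ for $n<i\le N$. For $v\in V_n$ and $y\in B(v,Rr_n)$,
\[
c_n(v)|f(y)-f(v)|^p\le C_A\,a^{\alpha(p-1)}E_{n,v}(f).
\]
\end{lemma}

\begin{proof}
Let $x_n=v$, and let $x_i\in V_i$ be nearest to $[y]$ for $n<i\le N$. By (G2), $x_i$ and $x_{i+1}$ are joined in $G_{i+1}$ by a path with at most $Ca^\alpha$ vertices, on which $c_{i+1}\ge c_i(x_i)$. By \eqref{e.path},
\[
c_i(x_i)|f(x_i)-f(x_{i+1})|^p\le C_Aa^{\alpha(p-1)}E_{n,v}(f).
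\]
Also $c_N(x_N)|f(y)-f(x_N)|^p\le E_{n,v}(f)$. Since $c_i(x_i)\ge2^{i-n}c_n(v)$, these increments can be summed.
\end{proof}

For a link $e$ of level $n$, label its ends $u_e,w_e\in V_n$, and put $B_e=B(u_e,(3M+2)r_n)$. This ball contains the $2r_n$-neighbourhoods of both stars. The next lemma is a Hardy inequality on half a link.

\begin{lemma}\label{l.hardy}
Assume $(\mathrm P_{n+1})$. Let $e$ be a link of level $n$ with $t_e\le(p-1)\ell$, and let $u$ be one of its ends. Let $S\subset V_{n+1}$ consist of points $x$ with $U(x)>0$ that have a nearest point $\pi(x)\in\Sigma$ on the half of $\sigma_e$ next to $K_u$, within $\rho$-distance $6s$ of $z_e$. If $F(u)=0$, then
\[
\sum_{x\in S}c_{n+1}(x)|F(x)|^p\le C_A\,\kappa^{-p}\int_{B_e}|F'|^p.
\]
\end{lemma}

\begin{proof}
Let $z_e=y_0,\dots,y_J=u$ be a simple path along that half of $\sigma_e$ and then through $K_u$. Then $J\le Ca^\alpha$ and $U(y_i)=\min(b\ell,t_e+\kappa i)$. For $l\le6s$ we have $U(y_l)\le p\ell$. Since $b-p=p^2$, \eqref{e.c} and $(\mathrm P_{n+1})$ give
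\[
c_{n+1}(y_l)^{1/p}|F(y_l)|\le C_A\sum_{i=l}^{J}\big(e^{-\kappa(i-l)/p}+a^{-p}\big)E_{n+1,y_i}(F)^{1/p}.
\]
The kernel has $\ell^1$-norm at most $C/\kappa+Ca^{\alpha-p}\le C/\kappa$. By Young's inequality,
\begin{equation}\label{e.1d}
\sum_{l\le6s}c_{n+1}(y_l)|F(y_l)|^p\le C_A\kappa^{-p}\int_{B_e}|F'|^p.
\end{equation}
For $x\in S$, a geodesic from $x$ to $\pi(x)$ has fewer than $b\ell$ steps, and $U$ increases by at least $1/2$ at each step. Consequently $\sum_{\pi(x)=y_l}c_{n+1}(x)\le Cc_{n+1}(y_l)$. Also, \eqref{e.path} and (G1) give
\[
\sum_{x\in S}c_{n+1}(x)|F(x)-F(\pi(x))|^p\le C_A\ell^{p+\alpha}\int_{B_e}|F'|^p.
\]
Since $\ell^{p+\alpha}\le\kappa^{-p}$, the lemma follows from \eqref{e.1d}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.ind}]
\emph{Step 1: the fixed point.} For each link $e$ of level $n<N$, define the effective conductance
\[
\sC_e=\min\Big\{\int_{B_e}|f'|^p:\ f(u_e)=0,\ f(w_e)=1\Big\}.
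\]
The minimum is attained by a function with values in $[0,1]$, because the problem reduces to finitely many variables. Both $\sC_e$ and $c_n(u_e)$ depend continuously on the parameters. Replace each $t_e$ by the point of $[0,b\ell]$ nearest to $t_e+1-\sC_e/c_n(u_e)$. This is a continuous self-map of a cube, so it has a fixed point. We use these parameters. They satisfy
\begin{equation}\label{e.fix}
t_e>0\ \Longrightarrow\ \sC_e\le c_n(u_e),\qquad\quad t_e<b\ell\ \Longrightarrow\ \sC_e\ge c_n(u_e).
\end{equation}

We argue by downward induction on $n$. At level $N$, let $\phi_x$ be $1$ at $x$ and its neighbours, $0$ at other vertices, and linear on edges. Integration along paths of bounded length gives $(\mathrm P_N)$ and $(\mathrm C_N)$ with a structural constant. Now let $n<N$, and assume both statements at all finer levels.

\emph{Step 2: the Poincar\'e inequality.} Call a link \emph{active} if $t_e>0$. Apply \eqref{e.path} to a path from $u_e$ to $w_e$ through the two nodes and $\sigma_e$. We have $U=b\ell$ on the nodes and $U\ge t_e$ on $\sigma_e$, so
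\[
c_n(u_e)\le C_A\big(a^{\alpha(p-1)-b-\tau}+a^{p-1-\tau}e^{-t_e}\big)\,\sC_e.
\]
The first term in parentheses tends to $0$ as $a\to\infty$. By \eqref{e.fix}, every active link therefore satisfies
\begin{equation}\label{e.pass}
e^{t_e}\le C_Aa^{p-1-\tau}\le a^{p-1}.
\end{equation}
Hence $t_e<b\ell$ for all links. Thus $\sC_e\ge c_n(u_e)$, with equality for active links. By Lemma~\ref{l.net}-(2), $(\mathrm P_n)$ holds with a structural constant.

Fix $v\in V_n$, and write $\|f\|^p=E_{n,v}(f)+c_n(v)|f(v)|^p$. Chaining links in the same way gives
\begin{equation}\label{e.val}
c_n(v)|f(w)|^p\le C\|f\|^p\qquad\text{for }w\in V_n\cap B(v,(M+4)r_n).
\end{equation}

\emph{Step 3: the cutoff function.} Let $B=V_{n+1}\cap B(v,2r_n)$. Let $W$ be the set of $w\in V_n$ whose star is at $\rho$-distance less than $2g$ from $B$. Then $W\subset B(v,(M+4)r_n)$. Let $\Omega$ be the union of $B$, the nodes $K_w$ with $w\in W$, and the closed halves of links next to these nodes.

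A \emph{boundary link} has exactly one end in $W$. There are boundedly many. Each has an inner half, contained in $\Omega$, and an outer half. We claim:
\begin{equation}\label{e.geo}
\begin{minipage}{0.83\textwidth}
if $y\in\Sigma\setminus\Omega$ and $\rho(y,\Omega)<g$, then $y$ is on the outer half of a boundary link $e$, and $\rho(y,\Omega)=\rho(y,z_e)$.
\end{minipage}
\end{equation}
Indeed, $y$ lies in $K_u$ or in a half-link next to $K_u$, for some $u\notin W$. So $\rho(y,B)\ge2g$. The separation of the network leaves only the stated possibility. The equality holds because a link is a shortest path between its nodes.

Let $\psi_0$ be the function of $\rho(\cdot,\Omega)$ that is $1$ on $[0,s]$, is $0$ on $[2s,\infty)$, and is linear in between. For each active boundary link, let $\psi_e$ be the analogous function of $\rho(\cdot,z_e)$, with thresholds $4s$ and $5s$. Let $h_e$ be a minimizer for $\sC_e$ with values in $[0,1]$. Replacing it by $1-h_e$ if needed, we arrange that it is $1$ at the inner end and $0$ at the outer end. With $I$ the interpolation at level $n+1$, set
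\[
\phi_0=I\psi_0,\qquad\zeta_e=I\psi_e,\qquad\phi=\phi_0+\sum_e\zeta_e(h_e-\phi_0).
\]
Sums over $e$ now run over the active boundary links. The $\zeta_e$ have disjoint supports and vanish on $B(v,r_n)$. It follows that $\one_{B(v,r_n)}\le\phi\le\one_{B(v,Rr_n)}$. Also,
\[
\phi'=\sum_e\zeta_eh_e'+\Big(1-\sum_e\zeta_e\Big)\phi_0'+\sum_e(h_e-\phi_0)\zeta_e'.
\]

We expand $\phi_0'$ and $\zeta_e'$ by \eqref{e.int}, using $|\nabla\psi_0|,|\nabla\psi_e|\le C/s$. Consider $x\in V_{n+1}$ with $U(x)>0$, and let $\pi(x)\in\Sigma$ be a nearest point. Both $\pi(x)$ and all vertices of $B(x,2Rr_{n+1})$ are within $\rho$-distance $s/10$ of $x$.
\begin{itemize}
\item If $|\nabla\psi_0|(x)\ne0$, then $\pi(x)\notin\Omega$, and \eqref{e.geo} gives $\rho(x,z_e)\le3s$ for some boundary link $e$. If $e$ is active, then $\zeta_e=1$ on $B(x,Rr_{n+1})$, so this term disappears.
\item If $|\nabla\psi_e|(x)\ne0$, then $\pi(x)\in\sigma_e$ and $3s<\rho(\pi(x),z_e)<6s$. If $\pi(x)$ is on the inner half, then $\phi_0=1$ on $B(x,Rr_{n+1})$. If it is on the outer half, then $\phi_0=0$ there, by \eqref{e.geo}. Call the sets of these points $S_e^{\mathrm{in}}$ and $S_e^{\mathrm{out}}$.
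\end{itemize}
Let $S_0$ consist of the vertices of $V_{n+1}\cap B(v,Rr_n)$ that satisfy $U=0$, or are within $\rho$-distance $3s$ of the midpoint of an inactive boundary link. We have shown that
\begin{equation}\label{e.der}
\begin{split}
|\phi'|^p\le{}&C\sum_e\one_{B_e}|h_e'|^p+\frac C{s^p}\sum_{x\in S_0}|\phi_x'|^p\\
&+\frac C{s^p}\sum_e\Big(\sum_{x\in S_e^{\mathrm{out}}}h_e^p|\phi_x'|^p+\sum_{x\in S_e^{\mathrm{in}}}(1-h_e)^p|\phi_x'|^p\Big).
\end{split}
\end{equation}

\emph{Step 4: the energy of the cutoff function.} We integrate $|f|^p$ against the three parts of \eqref{e.der}.

Let $w$ be the inner end of $e$. The function $|f-f(w)|^ph_e$ vanishes at both ends of $e$, so it can be used in the Euler--Lagrange equation of $h_e$. With H\"older's inequality this yields
\[
\int_{B_e}|f-f(w)|^p|h_e'|^p\le p^p\int_{B_e}|f'|^p.
\]
Since $\int_{B_e}|h_e'|^p=c_n(u_e)$, we obtain from \eqref{e.val}
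\begin{equation}\label{e.cac}
\int_{B_e}|f|^p|h_e'|^p\le C\|f\|^p.
\end{equation}
The constant here does not depend on $A$.

Next, \eqref{e.c}, \eqref{e.zone} and $1\le\alpha$ give
\[
\sum_{x\in S_0}c_{n+1}(x)\le C(a^{\alpha+\tau}+a^{1+\tau+\delta})c_n(v)\le Ca^{p-\varepsilon}c_n(v).
\]
So the second part contributes at most $C_Aa^{-\varepsilon}c_n(v)\|f\|_\infty^p$.

For the third part, let $F=fh_e$ and $S=S_e^{\mathrm{out}}$. Then $F$ vanishes at the outer end of $e$, $\osc_YF\le2\|f\|_\infty$, and $\int_{B_e}|F'|^p\le C\|f\|^p$ by \eqref{e.cac}. For $0\le j\le k$ and $x\in S$, $(\mathrm C_{n+1})$ gives
\[
\int|F|^p|\phi_x'|^p\le C_A\Big(a^{k-j}E_{n+1,x}(F)+c_{n+1}(x)|F(x)|^p+a^{2j\delta-\varepsilon}c_{n+1}(x)\|f\|_\infty^p\Big).
\]
Sum over $S$. Use bounded overlap for the first term and Lemma~\ref{l.hardy} for the second. For the third, \eqref{e.zone} and \eqref{e.pass} give $\sum_Sc_{n+1}\le C_Aa^{p+\delta}c_n(v)$. The set $S_e^{\mathrm{in}}$ is treated in the same way, with $F=f(1-h_e)$.

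Recalling that $s\asymp a$ and $\kappa s\asymp\ell$, we conclude that, for $0\le j\le k$,
\begin{equation}\label{e.master}
\int|f|^p|\phi'|^p\le\big(C_0+C_A\ell^{-p}+C_Aa^{k-j-p}\big)\|f\|^p+C_Aa^{(2j+1)\delta-\varepsilon}c_n(v)\|f\|_\infty^p,
\end{equation}
where $C_0$ is structural and independent of $A$.

\emph{Step 5: closing the induction.} Choose $A$ at least $C_0+1$ and at least the structural constants of Steps 1 and 2. Then take $a$ large. With $f=1$ and $j=k$, \eqref{e.master} gives $\int|\phi'|^p\le Ac_n(v)$, because $(2k+1)\delta<\varepsilon$. For $j<k$, apply \eqref{e.master} to $f-f(v)$. Since $p>1$ and $\delta>0$, this gives \eqref{e.cs} with index $j+1$. Finally, \eqref{e.cs} with index $0$ follows from the energy bound and Lemma~\ref{l.osc}, because $\alpha(p-1)<k$. Thus $(\mathrm C_n)$ holds with $\phi_v=\phi$. All requirements on $a$ were independent of $n$ and $N$.
\end{proof}

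\subsection{Passage to the limit}\label{s.lim}

Fix $a$ as in Proposition~\ref{p.ind}. From now on constants may depend on $a$.

\begin{proof}[Proof of Proposition \ref{p.con}]
Along a subsequence $N\to\infty$, the parameter of each link converges. Then so does each $c_n(x)$, and the limits satisfy \eqref{e.rec} and Lemma~\ref{l.har}. We denote them by $c_n$ again. Put $c(x,r)=c_n(v)$, where $n$ is the largest index with $r_n\ge r$ (or $n=0$ if $r>1$), and $v\in V_n$ is nearest to $x$. Property (1) follows from Lemma~\ref{l.har}.

Define discrete energy measures and energies by
\[
\Gamma^{(i)}\langle f\rangle=\sum_{x\in V_i}\sum_{y\sim x}c_i(x)|f(x)-f(y)|^p\,\delta_x,\qquad\sE^{(i)}(f)=\Gamma^{(i)}\langle f\rangle(X).
\]
We claim that, for $n\le i$, $v\in V_n$ and $x\in V_i\cap B(v,Rr_n)$,
\begin{equation}\label{e.mor}
c_n(v)|f(x)-f(v)|^p\le C\,\Gamma^{(i)}\langle f\rangle(B(v,Cr_n)).
\end{equation}
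Work first with the conductances for a finite $N>i$. By (G2),
\[
c_i(z)|\nabla f|(z)^p\le C\,\Gamma^{(i)}\langle f\rangle(B(z,Cr_i)),\qquad z\in V_i.
\]
So \eqref{e.int} and $(\mathrm C_i)$ bound $E_{n,v}(If)$ by the right side of \eqref{e.mor}. The same bound holds for $c_n(v)|If-f|^p$ at $x$ and at $v$, because $c_n(v)\le Cc_i$ at these points. Apply Lemma~\ref{l.osc} to $If$, and let $N\to\infty$. This proves the claim.

Summing \eqref{e.mor} over neighbours in $G_n$ gives
\begin{equation}\label{e.wm}
\sup_n\sE^{(n)}(f)\le C\liminf_{i\to\infty}\sE^{(i)}(f).
\end{equation}
Since $c_n\ge2^n$, \eqref{e.mor} also shows that a function on $V_*=\bigcup_nV_n$ with bounded energies is uniformly continuous. It therefore extends continuously to $X$. Fix a free ultrafilter on $\mathbb N$, and define
\[
\sF_p=\Big\{f\in C(X):\sup_i\sE^{(i)}(f)<\infty\Big\},\qquad\Gam f=\lim_i\Gamma^{(i)}\langle f\rangle,
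\]
where the limit is the weak limit along the ultrafilter. Let $\sE_p(f)=\Gam f(X)$. By \eqref{e.wm}, $\sE_p\asymp\sup_i\sE^{(i)}$. Passing to the limit in \eqref{e.mor} gives (2).

For finite $N$, $(\mathrm P_i)$ and $(\mathrm C_n)$ give $\sE^{(i)}(\phi_v)\le Cc_n(v)$ for $v\in V_n$ and all $i\le N$. Take a pointwise subsequential limit on $V_*$ as $N\to\infty$. It extends to a member of $\sF_p$ with energy at most $Cc_n(v)$, equal to $1$ on $B(v,r_n)$ and to $0$ off $B(v,(R+1)r_n)$. A truncated sum of boundedly many such functions, at the first level with $(R+2)r_n\le r$, gives (3).

We check the axioms for a doubling measure $m$. Properties (D2) and (D3) pass from the discrete measures to the limit, by testing against non-negative continuous functions. By (2), a Cauchy sequence in $\sF_p$ converges uniformly. It then converges in $\sF_p$, because $\sE_p\asymp\sup_i\sE^{(i)}$. The space $\sF_p$ is an algebra that contains the constants and separates points, so it is dense in $C(X)$. This proves (D1). Clarkson's inequalities pass to the limit, so $\sF_p$ is uniformly convex and hence reflexive. A bounded sequence in $\sF_p$ that converges in $L^p$ therefore converges weakly in $\sF_p$. The continuous seminorm $f\mapsto\Gam f(E)^{1/p}$ is weakly lower semicontinuous, which proves (D4).

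Finally, suppose $X$ is uniformly branching, and put $m_n=\sum_{v\in V_n}c_n(v)^{-\nu}\delta_v$. By \eqref{e.rec} and the choice of $Z_v$, the measure $m_{n+1}$ arises from $m_n$ by spreading the mass at each $v$ over $B(v,2r_n)$. So $m_n$ converges weakly to a probability measure $m$, and no mass moves farther than $3r_n$ after level $n$. By Lemma~\ref{l.har}, $m(B(v,4r_n))\asymp c_n(v)^{-\nu}$. Together with (1), this proves (4).
\end{proof}

\section{Application to diffusions and resistance forms}\label{s.app}

A Dirichlet form satisfies $\mathrm{HKE}(\beta)$ with respect to $\theta$ if its heat kernel obeys
\[
p_t(x,y)\le\frac C{m(B_\theta(x,t^{1/\beta}))}\exp\Big(-C^{-1}\big(\theta(x,y)^\beta/t\big)^{1/(\beta-1)}\Big),
\]
together with the lower bound $p_t(x,y)\ge C^{-1}/m(B_\theta(x,t^{1/\beta}))$ when $\theta(x,y)\le C^{-1}t^{1/\beta}$. For a strongly local regular Dirichlet form with $\mathrm{VD}$, \cite[Theorem~1.1]{EB26} states that
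\begin{equation}\label{e.eb}
\mathrm{HKE}(\beta)\iff\mathrm{PI}_2(\beta)\text{ and }\mathrm{Cap}_2(\beta)_\le.
\end{equation}

A \emph{resistance form} \cite{Kig12} is a Markovian quadratic form $(\sE,\sF)$ on functions on $X$ with the following properties. Its domain contains the constants and separates points. It vanishes exactly on the constants and is complete modulo them. Its \emph{resistance metric} $\mathcal R(x,y)=\sup\{|f(x)-f(y)|^2:\sE(f)\le1\}$ is finite. Sasaya \cite{Sas24} proved that $\ARC(X,\mathcal R)<2$ whenever $(X,\mathcal R)$ is complete, doubling and uniformly perfect.

\begin{proof}[Proof of Theorem \ref{t.dif}]
Sasaya's theorem gives (b)$\Rightarrow$(a). By \eqref{e.eb}, a form as in (c) is a $2$-structure. So Theorem~\ref{t.main}-(1) gives $Q\le\ds<2$, and (c)$\Rightarrow$(a).

Assume (a). Pass to an Ahlfors $\alpha$-regular metric with $\alpha<2$, and take the energy of Proposition~\ref{p.con} with $p=2$. It is a limit of quadratic forms, so it is quadratic. By (D1) and (D3), it is a regular Dirichlet form on $L^2(X,m)$ for every doubling measure $m$. If $f$ is constant near the support of $g$, then $\sE^{(i)}(f,g)=0$ for large $i$. Hence the form is strongly local. The identity
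\[
\sE^{(i)}(f,fg)-\tfrac12\sE^{(i)}(f^2,g)=\sum_{x\in V_i}\sum_{y\sim x}c_i(x)\,\frac{g(x)+g(y)}2\,(f(x)-f(y))^2
\]
shows in the limit that $\Gamma_2\langle f\rangle$ is the usual energy measure.

By (2) and (3) of Proposition~\ref{p.con}, the form is a resistance form with $\mathcal R(x,y)\asymp1/c(x,d(x,y))$. By (1), $\mathcal R$ is quasisymmetric to $d$. This proves (b).

For each doubling measure $m$, the proof of Theorem~\ref{t.main}-(2) produces a metric $\theta$ with $\mathrm{PI}_2(\beta)$ and $\mathrm{Cap}_2(\beta)_\le$, and \eqref{e.ds} gives $\ds<2$. So (c) follows from \eqref{e.eb}. The same proof realizes $\ds\le q$ for each $q\in(Q,2)$, so the infimum is $Q$. In the uniformly branching case it gives an Ahlfors-regular structure with $\ds=q$. Then the continuous version of the heat kernel satisfies $p_t(x,x)\asymp1/m(B_\theta(x,t^{1/\beta}))\asymp t^{-q/2}$ for $t\le1$.
\end{proof}

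Recall that a set $J$ is \emph{porous} in a space if every ball $B(x,r)$ contains a point at distance at least $\eta r$ from $J$, for some fixed $\eta>0$ and all $r$ up to the diameter of the space. A porous subset of an Ahlfors $\alpha$-regular space has Assouad dimension less than $\alpha$, with uniform constants \cite[Lemma~3.12]{BHR01}.

\begin{corollary}
Let $X$ be a compact, linearly connected, porous subset of the plane, or the boundary of a one-ended hyperbolic group of conformal dimension less than $2$. Then all conclusions \textup{(a)--(c)} of Theorem~\ref{t.dif} hold. In particular, $\ARC(X)$ is the infimum of the spectral dimensions of the sub-Gaussian diffusions in its conformal gauge.
\end{corollary}

\begin{proof}
In the first case $X$ has Assouad dimension less than $2$, so $\ARC(X)<2$ by \cite[Theorem~14.16]{Hei01}. In the second case $X$ is doubling, and it is linearly connected by \cite{BK05}.
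\end{proof}

\appendix
\section{Short paths and separated networks}\label{s.apdx}

We keep the setting of Proposition~\ref{p.con}.

\begin{lemma}\label{l.por}
If $X$ is uniformly branching, there is a structural $\gamma\in[1,\alpha)$ such that neighbours $u,v$ in $G_n$ are joined by a path of $G_{n+1}$ in $B(u,Cr_n)$ with at most $Ca^\gamma$ vertices.
\end{lemma}

\begin{proof}
By the theorem of Tukia and Mackay \cite{Mac08}, there is a structural $\lambda$ such that $u,v$ are joined by an arc $J$ whose subarcs satisfy $\diam J[x,y]\le\lambda d(x,y)$. We show that $J$ is porous.

Suppose every point of $B(x,r)$ is within $\eta'r$ of $J$. Take $x_1,x_2,x_3$ from the definition of uniform branching, with nearest points $y_1,y_2,y_3\in J$. Relabel them so that $y_2$ lies between the other two on $J$. Take a continuum in $B(x,r)$ from $x_1$ to $x_3$ at distance at least $\eta r$ from $x_2$. There is a chain in $J$ from $y_1$ to $y_3$, with steps at most $3\eta'r$, that stays within $\eta'r$ of this continuum. Two consecutive points of the chain enclose $y_2$ on $J$. Hence $x_2$ is within $(3\lambda+2)\eta'r$ of the continuum. This is impossible if $\eta'<\eta/(3\lambda+2)$.

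By the porosity bound recalled in Section~\ref{s.app}, at most $Ca^\gamma$ points of $V_{n+1}$ lie within $r_{n+1}$ of $J$, for some $\gamma<\alpha$. They form a connected subgraph containing $u$ and $v$. Since $J$ is connected, $\gamma\ge1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.net}]
\emph{Sliding.} Given an $h$-network and $h'\le h$, choose in each link a subpath of length $h'$, and give the two remaining pieces to the adjacent nodes. The result is an $h'$-network. Indeed, pieces of different links are $h$ apart, and along a link the distance to either of its nodes is the length parameter. Sliding preserves $\Sigma$ and does not enlarge any star.

\emph{Colours and rounds.} For each edge $uv$ of $G_n$, fix a path $\pi$ from $u$ to $v$ in $G_{n+1}\cap B(u,Cr_n)$ with at most $Ca^\gamma$ vertices. Colour these paths with a bounded number of colours, so that paths of the same colour are at $d$-distance more than $2r_n$. Let $h_0\le a/3$. Start with the $h_0$-network that has nodes $\{v\}$ and no links. Paths of the same colour are at $\rho$-distance more than $2h_0$.

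We treat the colours in turn. At the start of a colour, let $T_\pi$ be the set of $w\in V_n$ whose star is within $\rho$-distance $h_0$ of $\pi$. In each round of that colour, all new vertices will be within $h_0/4$ of some path $\pi$, and will be added only to stars of members of $T_\pi$. So throughout the colour, a star within $h_0$ of $\pi$ belongs to a member of $T_\pi$. Also, the radius of each star grows by at most $Cr_n$ per colour. Therefore $\#T_\pi$ is bounded.

\emph{One round.} Suppose the current network has separation $h=100h'\le h_0$. For each path $\pi$ of the current colour, from $u$ to $v$, let $S$ be the set of vertices joined to $u$ by chains of links within $T_\pi$. If $v\in S$, nothing is added for $\pi$. Otherwise let $\Sigma'$ consist of the nodes of $S$ and the links between them, and define $\Sigma''$ in the same way from $T_\pi\setminus S$. Then $\rho(\Sigma',\Sigma'')\ge h$, and the rest of $\Sigma$ is farther than $h$ from $\pi$.

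Let $y''$ be the first vertex of $\pi$ at distance $h/4$ from $\Sigma''$. Let $y'$ be the last earlier vertex at distance $h/4$ from $\Sigma'$. Between them, $\pi$ stays at distance at least $h/4$ from $\Sigma$. Extend this subpath by geodesics of length $h/4$ to points $z'\in\Sigma'$ and $z''\in\Sigma''$, and call the result $\omega$. On these two geodesics, the distance to $\Sigma$ equals the distance to $z'$ and to $z''$, respectively.

A link comes within $2h'$ of the points $z',z''$ for at most one path $\pi$. Each such point is within $2h'$ only of a part of the link of length at most $4h'$. So we can slide to a $2h'$-network whose links are at distance at least $2h'$ from all these points. Now $z'\in K_{w'}$ and $z''\in K_{w''}$, with $w'\in S$ and $w''\in T_\pi\setminus S$. Every point of $\Sigma$ at distance less than $2h'$ from $z'$ lies in $K_{w'}$, and likewise for $z''$ and $K_{w''}$. This remains true after sliding further to an $h'$-network.

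Make the last $h'$ edges of $\omega$, ending at $z''$, a new link, and add the rest of $\omega$ to $K_{w'}$. A point of $\Sigma$ at distance less than $h'$ from the new link is within less than $2h'$ of $z''$, so it lies in $K_{w''}$. A point of $\Sigma$ at distance less than $h'$ from the rest of $\omega$ is within less than $2h'$ of $z'$, so it lies in $K_{w'}$. The additions for different paths are more than $h_0$ apart. We thus have an $h'$-network, and $S$ has grown.

\emph{Conclusion.} After at most $\max_\pi\#T_\pi$ rounds, the ends of each path of the colour are joined by a chain of boundedly many links. So the total number of rounds is at most a structural number $J$. Given $h\le a/(3\cdot100^J)$, start with $h_0=100^Jh$, slide to separation $h$ at the end, and delete repeated links between the same two nodes. Each node lies in the union of boundedly many paths $\pi$ and geodesics of length at most $a$, so it has at most $Ca^\gamma$ vertices. This proves the lemma.
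\end{proof}

\begin{thebibliography}{BHR01}
\bibitem[AA26]{AA26} R.~Anttila and R.~Anttila, One-dimensional Dirichlet forms with prescribed H\"older regularity, arXiv:2609.12186.
\bibitem[Ant25]{Ant25} R.~Anttila, An approach to sub-Gaussian heat kernel estimates via analysis on metric spaces, arXiv:2509.04155.
\bibitem[BB89]{BB89} M.~T.~Barlow and R.~F.~Bass, The construction of Brownian motion on the Sierpi\'nski carpet, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 25 (1989).
\bibitem[BB04]{BB04} M.~T.~Barlow and R.~F.~Bass, Stability of parabolic Harnack inequalities, \emph{Trans. Amer. Math. Soc.} 356 (2004).
\bibitem[BHR01]{BHR01} M.~Bonk, J.~Heinonen and S.~Rohde, Doubling conformal densities, \emph{J. Reine Angew. Math.} 541 (2001).
\bibitem[BK05]{BK05} M.~Bonk and B.~Kleiner, Quasi-hyperbolic planes in hyperbolic groups, \emph{Proc. Amer. Math. Soc.} 133 (2005).
\bibitem[Car13]{Car13} M.~Carrasco Piaggio, On the conformal gauge of a compact metric space, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013).
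\bibitem[Che26]{Che26} A.~Chen, Walk dimension and vanishing curve modulus in metric measure spaces, arXiv:2606.27869.
\bibitem[EB26]{EB26} S.~Eriksson-Bique, On the resistance conjecture, arXiv:2602.05477.
\bibitem[Hei01]{Hei01} J.~Heinonen, \emph{Lectures on Analysis on Metric Spaces}, Springer, 2001.
\bibitem[KM23]{KM23} N.~Kajino and M.~Murugan, On the conformal walk dimension: quasisymmetric uniformization for symmetric diffusions, \emph{Invent. Math.} 231 (2023).
\bibitem[Kig12]{Kig12} J.~Kigami, Resistance forms, quasisymmetric maps and heat kernel estimates, \emph{Mem. Amer. Math. Soc.} 216 (2012).
\bibitem[Kig20]{Kig20} J.~Kigami, \emph{Geometry and Analysis of Metric Spaces via Weighted Partitions}, Lecture Notes in Math. 2265, Springer, 2020.
\bibitem[Kig23]{Kig23} J.~Kigami, \emph{Conductive Homogeneity of Compact Metric Spaces and Construction of $p$-Energy}, Mem. Eur. Math. Soc. 5, 2023.
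\bibitem[KZ92]{KZ92} S.~Kusuoka and X.~Y.~Zhou, Dirichlet forms on fractals: Poincar\'e constant and resistance, \emph{Probab. Theory Related Fields} 93 (1992).
\bibitem[Lin90]{Lin90} T.~Lindstr\o m, Brownian motion on nested fractals, \emph{Mem. Amer. Math. Soc.} 83 (1990).
\bibitem[Mac08]{Mac08} J.~M.~Mackay, Existence of quasi-arcs, \emph{Proc. Amer. Math. Soc.} 136 (2008).
\bibitem[Mur20]{Mur20} M.~Murugan, On the length of chains in a metric space, \emph{J. Funct. Anal.} 279 (2020).
\bibitem[Mur25]{Mur25} M.~Murugan, Diffusions and random walks with prescribed sub-Gaussian volume and escape time estimates, \emph{Ann. Probab.}, to appear.
\bibitem[Mur26]{Mur26} M.~Murugan, Poincar\'e inequalities on generalized Sierpi\'nski carpets, arXiv:2612.16067.
\bibitem[MS25]{MS25} M.~Murugan and R.~Shimizu, First-order Sobolev spaces, self-similar energies and energy measures on the Sierpi\'nski carpet, \emph{Comm. Pure Appl. Math.} 78 (2025).
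\bibitem[Sas24]{Sas24} K.~Sasaya, Some inequalities between Ahlfors regular conformal dimension and spectral dimensions for resistance forms, \emph{Potential Anal.} 61 (2024).
\bibitem[TW06]{TW06} J.~T.~Tyson and J.-M.~Wu, Quasiconformal dimensions of self-similar fractals, \emph{Rev. Mat. Iberoam.} 22 (2006).
\bibitem[VK87]{VK87} A.~L.~Vol'berg and S.~V.~Konyagin, On measures with the doubling condition, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 51 (1987).
\end{thebibliography}

\end{document}
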